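# The strong maximal function along monomial curves in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The maximal function obtained by dilating the three coordinates of a curve $(s^{d_1},s^{d_2},s^{d_3})$ independently is shown to be bounded on $L^p(\mathbb R^3)$ for $p\ge 8$.

Fix integers $0<d_1<d_2<d_3$, and let $\mathcal M$ be the strong maximal operator along the corresponding monomial curve,
$$
\mathcal Mf(x)=\sup_{a\in\mathbb R^3}\int_0^1\bigl|f(x_1+a_1s^{d_1},\,x_2+a_2s^{d_2},\,x_3+a_3s^{d_3})\bigr|\,ds .
$$
The main case is the twisted cubic. The problem is this:
$$
\textit{Is $\mathcal M$ bounded on $L^p(\mathbb R^3)$ for some finite $p$?}
$$

Marletta and Ricci [MR] proved that the planar analogue is bounded for $p>2$. Dyadic $a_j$ are covered by the theory of Ricci and Stein [RS]. The case $a_1=a_2=a_3$ is due to Pramanik and Seeger [PS], and the sharp range $p>3$ for nondegenerate arcs was found in [BGHS] and [KLO1]. Maximal theorems with several continuous parameters are known for plane curves and hypersurfaces; see [LLO], [CGY], [Z] and [C]. For a two-parameter family of helices, [PS] gives estimates with a loss of derivatives.

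After reparametrization, the supremum in $\mathcal M$ involves two essential continuous parameters, and Sobolev embedding in these costs $2/p$ derivatives. Local smoothing under isotropic dilation gains any order below $2/p$. This was proved for $p\ge10$ by Ko, Lee and Oh [KLO2], and for $p\ge 8$ by Gan, Maldague and Oh [GMO]. That is, if $\gamma',\gamma'',\gamma'''$ are independent on the support of the cutoff $\chi$, and $\widehat f$ is supported in $|\xi|\sim\lambda\geq 1$, then
$$
\Bigl\|\int f(x+\varrho\gamma(s))\chi(s)\,ds\Bigr\|_{L^8(\mathbb R^3\times[1,2],\,dx\,d\varrho)}\le C_\epsilon\lambda^{-\frac14+\epsilon}\|f\|_8 .\tag{1}
$$
The order $2/p$ cannot be exceeded [KLO2]. Thus these results bound a localized $\mathcal M$ with a loss of $\epsilon$ derivatives. To our knowledge no bound on $L^p$ itself was known.

**Theorem.** *The operator $\mathcal M$ is bounded on $L^p(\mathbb R^3)$ for $8\le p\le\infty$.*

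It follows that the averages of $f\in L^8_{\rm loc}$ over these curves converge to $f$ almost everywhere as $a\to0$ without restriction. It also follows that there are no Nikodym sets: given a null set, for almost every $x$ each of the curves issuing from $x$ meets it for only a null set of $s$.

If two exponents coincide, the planar Nikodym set shows that no finite $p$ works. The theorem also fails for $p\le3$, as one sees from $f(y)=|y|^{-1}/\log(1/|y|)$ near the origin. We do not settle the range $3<p<8$. The exponent $8$ comes from (1); using [KLO2] instead, the same proof gives $p\ge10$.

The proof finds a gain of more than $2/p$ derivatives away from four exceptional cones of frequencies. Decoupling gives exactly $2/p$, up to $\epsilon$ (Lemma 1). We show that along most curves the function oscillates in essentially one normal direction at each time (Lemma 2). For such functions decoupling can be improved (Lemma 6), by means of a sum-product argument in the dual numbers (Lemma 3).

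Below, *spectrum* means Fourier support, and *negligible* means $O(\lambda^{-M})$ for every $M$. We fix a smooth $0\le\phi\le 1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

We start by localizing. For $u\in\mathbb R^2$ let
$$
\gamma_u(s)=e^{u_1}\bigl(s^{d_1},s^{d_2},e^{u_2}s^{d_3}\bigr),\qquad T_uf(x)=\int f(x+\gamma_u(s))\chi(s)\,ds,
$$
where $0\le \chi\in C_c^\infty(0,\infty)$ equals $1$ on $[\frac12,4]$. It is enough to prove that, for some $c>0$,
$$
\Bigl\|\sup_{|u|\le C}|T_uf|\Bigr\|_8\lesssim\lambda^{-c}\|f\|_8\quad\text{if $f$ has spectrum in }|\xi|\sim\lambda\ge1 .\tag{2}
$$

To see this, take $a_j>0$ and $f\ge0$, split the $s$ integral dyadically, and rescale $s$. Then $\mathcal M$ is dominated by the supremum of the conjugates of $T_u$ by the dilations $\operatorname{diag}(2^{k_j})$, over $|u|\le C$ and $k\in\mathbb Z^3$. Let $\widehat\varphi=\phi$ and, as in [RS], write each coordinate point mass as $(\delta-\varphi)+\varphi$. The factors $\varphi$ are controlled by one-dimensional Hardy–Littlewood operators. There remain the measures
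$$
\int\bigotimes_{j\in J}\bigl(\delta_{\gamma_{u,j}(s)}-\varphi\bigr)\chi(s)\,ds\quad\text{on }\mathbb R^J,\qquad J\subset\{1,2,3\}.
$$
On frequencies $|\xi_j|\sim2^{l_j}$, cancellation and Sobolev embedding bound their maximal operators in $u$ by $C2^{\min l_j}(1+2^{\max l_j})^2$. Estimate (2) passes to the coordinate projections of $\gamma_u$, by testing on functions that vary slowly in the other variables. Expanding the product therefore gives the second bound $C2^{-c\max l_j}$ when $\max l_j$ is large. The minimum of the two bounds is summable in $l$. Finally, replace $\sup_k$ by the $\ell^8$ norm, and use $\sum_k\|f_k\|_8^8\lesssim\|f\|_8^8$ for the product Littlewood–Paley pieces.

We next remove the exceptional frequencies. Let $F(x,u)$ be $T_uf(x)$ times a smooth cutoff in $u$. Up to a negligible error its spectrum in $u$ lies in $|\zeta|\lesssim\lambda$. With $\eta_j=\xi_j\gamma_{u,j}(s)$, the three linear forms
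$$
s\,\xi\cdot\gamma_u'=\sum d_j\eta_j,\qquad \nabla_u(\xi\cdot\gamma_u)=(\eta_1+\eta_2+\eta_3,\ \eta_3)
$$
are independent. Hence each of the four forms
$$
\eta_1,\qquad\eta_2,\qquad\eta_3,\qquad s^2\xi\cdot\gamma_u''=\sum d_j(d_j-1)\eta_j
$$
equals $e_i\cdot\nabla_u(\xi\cdot\gamma_u)$ modulo $\sum d_j\eta_j$, for a fixed vector $e_i\ne0$.

Let $\sigma=\lambda^{-\kappa}$, where $\kappa>0$ will be chosen last, and let $\Pi_i$ have multiplier $\phi(e_i\cdot\zeta/\sigma\lambda)$. Bernstein's inequality and (1) give
$$
\Bigl\|\sup_u\Bigl|\Pi_i\prod_{j<i}(1-\Pi_j)F\Bigr|\Bigr\|_8\lesssim\sigma^{1/8}\lambda^\epsilon\|f\|_8 .
$$
To treat $\prod_i(1-\Pi_i)F$, cut $(\xi/\lambda,u,s)$ smoothly into $\sigma^{-C}$ cubes of side $\sigma^3$. Integration by parts in $s$ and $u$ shows that a cube contributes negligibly unless, writing $\xi$ for $\xi/\lambda$, we have throughout it
$$
|\xi|\sim1,\qquad|\xi\cdot\gamma_u'|\lesssim\sigma^3,\qquad|\xi_1|,\ |\xi_2|,\ |\xi_3|,\ |\xi\cdot\gamma_u''|\gtrsim\sigma .\tag{3}
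$$

Fix such a cube, and rescale $x$ and $u$ by $\lambda$. From now on
$$
F(x,u)=\int f\bigl(x+\lambda\gamma_{u/\lambda}(s)\bigr)\chi_0(s)\,ds,
$$
where the spectrum of $f$, the point $u/\lambda$, and the support of $\chi_0$ are confined to the cube or a fixed dilate of it. By Bernstein's inequality in $u$, it suffices to show $\|F\|_8\lesssim\lambda^{-c}\|f\|_8$, with $c$ independent of small $\kappa$. By interpolation with $L^\infty$ we may assume that $|f|\lesssim1$ and $\|f\|_2^2\lesssim|E|$, and prove $\|F\|_7^7\lesssim\lambda^{-c}|E|$. This follows from the two estimates
$$
\|F\|_6^6\lesssim\sigma^{-C}\lambda^{C\epsilon}|E|,\qquad\bigl|\{|F|>\lambda^{-c}\}\bigr|\lesssim\lambda^{-c}|E| .\tag{4}
$$

The first comes from an estimate for the light cone. This way of treating averages over space curves goes back to [OSS], and the iteration we use is that of [PS]. Put $\Lambda\sim\lambda^{1/2-\epsilon}$.

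**Lemma 1.** *Fix $u_2$. For $s\in\operatorname{supp}\chi_0$ let $h(\cdot,s)$ have spectrum in the cube above and in the slab $|\xi\cdot\gamma'_{u/\lambda}(s)|\lesssim1/\Lambda$, and let $h=0$ for other $s$. For an interval $\theta$ with $1/\Lambda\le|\theta|\le1$,*
$$
\iint_{|u_1|\lesssim\lambda}\Bigl|\frac1{|\theta|}\int_\theta h(x+\lambda\gamma_{u/\lambda}(s),s)\,ds\Bigr|^6dx\,du_1\lesssim\frac{\sigma^{-C}\lambda^{1+C\epsilon}}{(\Lambda|\theta|)^3}\cdot\frac1{|\theta|}\int_\theta\|h(\cdot,s)\|_6^6\,ds .
$$

*Proof.* Write $\lambda\gamma_{u/\lambda}=\varrho\gamma$ with $\varrho=\lambda e^{u_1/\lambda}$, and localize by a Schwartz function of $\varrho/\lambda$ with compact spectrum. For a frequency $(\xi,\tau)$ dual to $(x,\varrho)$, set $\Phi=\xi\cdot\gamma-\tau$. On the spectrum of the contribution of $s$ we have $|\Phi(s)|\lesssim1/\lambda$ and $|\Phi'(s)|\lesssim1/\Lambda$. By (3), $\Phi''$ has a fixed sign and a fixed dyadic size $\gtrsim\sigma$. So $\Phi$ has a critical point $s_*=s+O(1/\sigma\Lambda)$, where $|\Phi|\lesssim1/\sigma\Lambda^2$.

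If $|s-s_0|\le\rho$ and $t=(s_0-s_*)/\rho$, Taylor's formula gives
$$
\bigl(\rho^{-2}\Phi(s_0),\,\rho^{-1}\Phi'(s_0),\,\Phi''(s_0)\bigr)=\Phi''(s_0)\Bigl[(t^2/2,\,t,\,1)+O\bigl(\rho/\sigma+(\sigma\Lambda\rho)^{-2}\bigr)\Bigr].
$$
The left side is linear in $(\xi,\tau)$. The theorem of [BD] gives $\ell^2$ decoupling in $L^6$, with constant $C_{\epsilon'}\delta^{-\epsilon'}$, of the $\delta$-neighborhood of the cone into sectors of angle $\delta^{1/2}$. It therefore decouples an interval of length $\rho$ into intervals of length $\rho^{3/2}\sigma^{-1/2}+1/\sigma\Lambda$.

Use the triangle inequality down to length $\sigma\lambda^{-\epsilon}$, apply this step $O(1/\epsilon)$ times, and use the triangle inequality from length $C/\sigma\Lambda$ to $1/\Lambda$. The inequalities of Hölder and Minkowski finish the proof. ∎

For $v$ in a bounded subset of the plane $v_1=1$, let $\mathcal A_vf(y)=\Lambda^{-1}\int_0^\Lambda f(y+tv)\,dt$. We may assume that $\Lambda=L^{100}$ with $L$ an integer, and we put $N=L^{1/100}$. The next proof sorts by amplitude at successive scales, somewhat as in [GMW].

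**Lemma 2.** *Let $f_i$ be at most $N$ functions bounded by $1$, with spectra in a fixed ball. Suppose that $|\xi_2\xi_3'-\xi_3\xi_2'|\ge1/N$ when $\xi,\xi'$ lie in the spectra of different $f_i$. For large $\Lambda$,*
$$
\sum_i\ \sup_{|y'|\le N}|\mathcal A_vf_i(y+y')|\le2
$$
*outside a set of $(y,v)$ of measure at most $\Lambda^{-3/2}\sum\|f_i\|_2^2$.*

*Proof.* Put $n=100$. For $0\le k\le n$ let $v^k$ be obtained by rounding $(v_2,v_3)$ down to the grid $N^{-2}L^{-k}\mathbb Z^2$. Take a Schwartz function $\psi$ with compact spectrum and $|\psi|\le\psi(0)=1$. For $f=f_i$ define a function of $(y,v)$ with values in $L^2(dy')$, and operators on such functions, by
$$
\mathbf f(y,v)(y')=\psi(y'/L^2)\int_0^1f(y+y'+tv^0)\,dt,
$$
$$
U_k\mathbf g(y,v)(y')=\frac1L\sum_{j=0}^{L-1}\mathbf g(y+jL^{k-1}v^{k-1},v)\bigl(y'+jL^{k-1}(v^k-v^{k-1})\bigr).
$$
Expanding $t\in[0,\Lambda]$ in base $L$ shows that
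$$
U_n\cdots U_1\mathbf f(y,v)(y')=\mathcal A_vf(y+y')+O(N^{-2}),\qquad|y'|\le N .
$$

Let $a=(a_0,\dots,a_n)$, where each $a_k$ is $0$ or a dyadic multiple of $1/L$ in $[1/L,CL^3]$. Define $\mathbf f^a_k=\chi_k^aU_k\mathbf f^a_{k-1}$, reading $U_0\mathbf f_{-1}^a$ as $\mathbf f$. Here $\chi^a_k(y,v)$ is the indicator of $\|U_k\mathbf f_{k-1}^a\|\in[a_k,2a_k)$, or of $\|U_k\mathbf f_{k-1}^a\|<1/L$ if $a_k=0$. These functions depend on $v$ only through $v^k$, and $\sum_a\mathbf f_n^a=U_n\cdots U_1\mathbf f$.

If some $a_k=0$, then $|\mathbf f_n^a|\lesssim1/L$ by Bernstein's inequality. In all cases $|\mathbf f_n^a|\le\mathbb E\,w^a$, where $\mathbb E$ averages over the digits $j_1,\dots,j_n$ and
$$
w^a=\prod_{k=0}^n\chi_k^a\Bigl(y+\sum_{l>k}j_lL^{l-1}v^{l-1},\,v\Bigr).
$$
Note that $\sum_aw^a=1$. Let $w_i\in\{0,1\}$ be the sum of the $w^a$ belonging to $f_i$ for which no $a_k$ vanishes. The sum in the lemma is then at most
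$$
1+\sum_{i\ne i'}\mathbb E\,w_iw_{i'}+O(1/N).
$$

Fix $i\ne i'$, and use primes for the objects belonging to $f_{i'}$. Given $y$ and $v^{k-1}$, we have $v^k-v^{k-1}=N^{-2}L^{-k}(0,m)$ with $m\in\{0,\dots,L-1\}^2$. For $\xi,\xi'$ in the two spectra, the points $N^{-2}L^{-1}(\xi\cdot(0,m),\,\xi'\cdot(0,m))$ are small and $\gtrsim N^{-3}L^{-1}$ apart. Plancherel's theorem in $y'$ and the large sieve inequality in two variables give
$$
\operatorname{avg}_m\|U_k\mathbf f^a_{k-1}\|^2\,\|U_k\mathbf f'^{\,a'}_{k-1}\|^2\lesssim N^6L^{-2}(a_{k-1}a'_{k-1})^2 .
$$
Thus both indicators at level $k$ equal $1$ for at most a fraction $CN^6L^{-2}(a_{k-1}a_{k-1}'/a_ka_k')^2$ of the $m$. The factors at lower levels do not depend on $m$.

Apply this for $k=n,\dots,1$, translating in $y$ after each step. The amplitudes telescope to at most $CL^{16}$, and $\iint\chi_0^a\lesssim L^8\|f_i\|_2^2$. Hence
$$
\iint\mathbb E\,w_iw_{i'}\,dy\,dv\lesssim(\log L)^C(N^6L^{-2})^{100}L^{24}\|f_i\|_2^2=(\log L)^CL^{-170}\|f_i\|_2^2 .
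$$
Chebyshev's inequality gives the lemma. ∎

The next two lemmas concern a model surface. Let $S$ be large, and let $D$ be a real polynomial of bounded degree with $|D|\le2$ on $[0,1]$. Let $\nu$ be a complex measure on $[0,1]\times[-1,1]$ such that the projection of $|\nu|$ to the first variable is at most $A\,dt$. For $P,Q\in\mathbb R^2$ put
$$
X(t,r)=\bigl(t,\ t^2,\ r,\ tr+D(t)\bigr),\qquad\widehat\nu(P,Q)=\int e^{i(P,Q)\cdot X}d\nu,
$$
and let $\mathcal B=[-S^2,S^2]^2\times[-S,S]^2$. The Tomas–Stein inequality for the parabola gives
$$
\int|\widehat\nu(P,Q)|^6\,dP\lesssim A^6\qquad\text{for every }Q.\tag{5}
$$

In Lemma 3 we assume $A\ge\log S$. We write $a\lessapprox b$ for $a\le A^Cb$, and $a\approx b$ for $|a-b|\lessapprox1/S$. A set is *large* if its measure is $\gtrapprox1$, and *few* means $\lessapprox1$. The exponent $C$ increases a bounded number of times. We use the Balog–Szemerédi–Gowers theorem, Plünnecke's inequality and Ruzsa's covering lemma, all found in [TV]. The notation $mH$ means an $m$-fold sumset, with $m$ bounded.

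**Lemma 3.** *Suppose that $|\widehat\nu|\ge\frac14$ on a subset of $\mathcal B$ of measure $S^2/A$. Then there are polynomials $q,\tilde q$ of degree at most two such that $tq+D\approx\tilde q$ on $[0,1]$ and $|\nu|\{r\approx q(t)\}\gtrapprox1$.*

*Proof.* Push $|\nu|$ forward by $X$ and round to the lattice $(S^{-2}\mathbb Z)^2\times(S^{-1}\mathbb Z)^2$. The resulting measure $\omega$ satisfies
$$
\|\omega*\omega\|_{\ell^2}^2\lessapprox S^{-4}\lessapprox\|\omega*\omega*\omega*\omega\|_{\ell^2}^2 .
$$
The first inequality follows by projecting to the parabola, and the second from $\int_{\mathcal B}|\widehat\nu|^8\gtrapprox S^2$. After dyadic pigeonholing, the Balog–Szemerédi–Gowers theorem gives a set $H_0$ with $\omega*\omega(H_0)\gtrapprox1$ and $\#(H_0+H_0)\lessapprox\#H_0\lessapprox S^4$.

Thicken $H_0-H_0$ by a bounded number of lattice cells. We get a bounded symmetric $H\subset\mathbb R^4$ with $|mH|\lessapprox S^{-2}$, and a set $Y$ with $|\nu|(Y)\gtrapprox1$ and $X(Y)-X(Y)\subset H$. The projection of $H$ to the first two coordinates contains the points $(t-t',t^2-t'^2)$ for a large set of $t,t'$, so it is large. Comparing with $|(m+2)H|$, we find that
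$$
\text{each fiber of $mH$ over the first two coordinates is covered by few discs of radius $1/S$.}\tag{6}
$$
In particular there are a large set $J$ and a function $r(t)$ on $J$, with graph in $Y$, such that the fiber measure of $|\nu|$ over each $t\in J$ has mass $\gtrapprox1$ within $2/S$ of $r(t)$. Write $X(t)=X(t,r(t))$, and let $Z(t)$ denote its last two coordinates.

We first study differences of $r$. All points at which $r$ is evaluated are required to lie in $J$. Since $\Delta_h\Delta_kX=(0,2hk,\Delta_h\Delta_kZ)\in2H$, Cauchy–Schwarz and (6) give a function $\psi$ such that
$$
\Delta_h\Delta_kZ(t)\approx\psi(hk)
$$
on a large set $\mathcal T$ of $(t,h,k)$ with $h>0$. Discarding part of $\mathcal T$, we may assume that the distribution of $hk$ has density $\gtrapprox1$ at each value attained. By Cauchy–Schwarz again, $(t,h,k)$ and $(t+l,h,k)$ both lie in $\mathcal T$ for a large set of $(t,h,k,l)$, with $|h|,|k|,|l|\gtrapprox1$. On this set
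$$
\Delta_h\Delta_k\Delta_lZ(t)\approx0 .\tag{7}
$$
The product rule for differences turns (7) into
$$
l\,\Delta_h\Delta_kr+h\,\Delta_k\Delta_lr+k\,\Delta_h\Delta_lr+\Delta_h\Delta_k\Delta_lD\approx0 .
$$
Let $\psi_1$ be the first component of $\psi$. Using (6) twice more, we obtain functions $\psi',\psi''$ such that, on a large subset,
$$
\frac{\psi_1(hk)}{hk}+\frac{\psi'(kl)}{kl}+\frac{\psi''(hl)}{hl}\approx-\frac{\Delta_h\Delta_k\Delta_lD(t)}{hkl}.
$$

The left side does not depend on $t$. By the Remez inequality, the coefficients of $D$ of degree at least four are $\approx0$, so the right side is $\approx$ a constant. The products $hk,kl,hl$ are independent variables, with Jacobian $2|hkl|$. Freezing the last two, we get $\psi_1(x)\approx2ax$ for a large set of attained values $x$, where $|a|\lessapprox1$. Hence $\Delta_h\Delta_kr\approx2ahk$ on a large part of $\mathcal T$.

Consequently, for a large set of $h\gtrapprox1$ there is a large $J_h\subset J$ on which $\Delta_hr(t)\approx2aht+\text{const}$. Let $D_3$ be the cubic coefficient of $D$, and put $\tilde r=r+(2a+3D_3)t^2$. On $J_h$ we then have
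$$
\Delta_h(t^2)=2ht+h^2,\qquad\Delta_h(tr+D)\approx h\tilde r(t)+\beta_ht+\text{const},\qquad|\beta_h|\lessapprox1.\tag{8}
$$

We now show that $\tilde r$ is affine on a large set. The maps $M_{\alpha,\beta}(x,y)=(\alpha x,\alpha y+\beta x)$ form the ring of dual numbers. We use an approximate subring as in [BKT], and a halving argument as in [GKZ].

Let $K$ be the set of $(x,y)$ such that $(0,2x,y',y'')\in2H$ for some $y'$ and some $y''\approx y$. By (6), $|mK|\lessapprox1/S$. If $\Gamma_h$ is the vertical $1/S$-neighborhood of the graph of $\tilde r$ over $J_h$, then (8) says that
$$
M_{h,\beta_h}(\Gamma_h-\Gamma_h)\subset K .\tag{9}
$$
Thus $|K|\gtrapprox1/S$, and $mK$ is covered by few translates of $2K$.

Call $M=M_{\alpha,\beta}$ *good* if $|\alpha|,|\beta|\lessapprox1$ and $M(2K)$ is covered by few translates of $2K$. Sums, differences and products of two good maps are good. If $1\lessapprox|\alpha|$ and $|\alpha|,|\beta|\lessapprox 1$, Ruzsa's lemma shows that $M$ is good exactly when $|M(4K)\cap4K|\gtrapprox1/S$; in that case $M^{-1}$ is good too. Moreover,
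$$
M_{0,\beta}\text{ good}\quad\Longrightarrow\quad\beta\approx0,\tag{10}
$$
because $K$ has large projection to the first axis, so that $|K+M_{0,\beta}K|\gtrapprox|\beta|$.

Choose $h_0$ so that $J_h\cap J_{h_0}$ is large for a large set of $h<h_0$. By (9), each of the corresponding maps $M_{h,\beta_h}M_{h_0,\beta_{h_0}}^{-1}$ sends a subset of $K$ of measure $\gtrapprox1/S$ into $K$. These maps are therefore good, and their diagonal entries form a large set $B\subset(0,1)$.

By Cauchy–Schwarz, every $x\in[1,2]$ can be written as $(b_1-b_2)/(b_3-b_4)$ with $b_i\in B$ and $|b_3-b_4|\gtrapprox1$. Subtracting the identity, we obtain a good map $M_{x,\beta(x)}$ for every $x\in[0,1)$, with uniform constants. By (10), $2\beta(x)\approx\beta(2x\bmod1)$. Taking suprema gives $\sup|\beta|\approx0$. By (10) again, the maps defining $B$ are $\approx$ scalar.

Fubini's theorem now gives $z\in K$, with $|z_1|\gtrapprox1$, such that $bz$ has vertical distance $\approx0$ from $K$ for a large set of $b$. The vertical $1/S$-neighborhood $K'$ of these points satisfies $|K+K'|\lessapprox|K'|$. So $K$ is covered by few translates of $K'-K'$, which lies within $2/S$ of a line. By (9), $\tilde r$ is $\approx$ an affine function on a large set.

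Thus $r\approx q$ on a large subset of $J$, with $q$ quadratic. The proof of (7) applies to this subset. It shows that the cubic coefficient of $tq+D$ is $\approx0$. ∎

Let $r_*$ be the maximum of $|r|$ on the support of $\nu$. Call a polynomial $q$ of degree at most two *flat* if, on $[0,1]$, we have $|q|\le S^{1/100}(r_*+S^{-1/2})$ and $tq+D$ is within $S^{-1/2}$ of a quadratic. For each flat $q$, let $\nu_q$ be the product of $\nu$ with some function that is bounded by $1$ and equals $1$ where $|r-q(t)|\le\frac12S^{-1/8}$.

**Lemma 4.** *There is $\epsilon_1>0$ with the following property. If $S$ is large and $A\le S^{\epsilon_1}$, the set of points of $\mathcal B$ at which $|\widehat\nu|\ge1$, but $|\widehat{\nu_q}|\le\frac12$ for every flat $q$, has measure $O(S^{2-\epsilon_1})$.*

*Proof.* Let $\epsilon_1\ll\delta\ll1$. Successively remove from $\nu$ its restrictions $\nu_i$ to strips $|r-q_i(t)|\le S^{-1/2}$ that carry remaining mass at least $S^{-\delta}$, where $q_i$ is quadratic and $tq_i+D$ is within $S^{-1/2}$ of a quadratic $\tilde q_i$. There are at most $S^{2\delta}$ steps, and each $q_i$ is flat by the Remez inequality. By Lemma 3, the transform of the remainder is less than $\frac14$ outside a set of measure $S^{2-\epsilon_1}$. At the other points in question there is an $i$ with
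$$
|\widehat{\nu_i}|\ge S^{-3\delta},\qquad|\widehat\nu-\widehat{\nu_{q_i}}|\ge\tfrac12 .\tag{11}
$$

Fix $i$, and restrict $Q$ to a square of side $S^{1/4}$ with center $Q^0$. Define $P'$ by requiring that, up to a constant,
$$
P'\cdot(t,t^2)=P\cdot(t,t^2)+(Q-Q^0)\cdot(q_i,\tilde q_i).
$$
Then $|\widehat{\nu_i}(P,Q)|=|\widehat{\nu_i}(P',Q^0)|+O(AS^{-1/4})$. By (5), the first condition in (11) confines $P'$ to a set of measure $S^{C\delta}$.

For fixed $P'$, up to a unimodular factor, $\widehat\nu-\widehat{\nu_{q_i}}$ is a superposition of exponentials in $Q$ with frequencies
$$
(r-q_i(t))\,(1,t)+O(S^{-1/2}),\qquad|r-q_i(t)|\ge\tfrac12S^{-1/8}.
$$
Two of these are within $O(S^{-1/4})$ only if $|t-t'|\lesssim S^{-1/8}$. The mean square over the square is therefore $O(A^2S^{-1/8})$. Summing over squares and $i$, we see that (11) holds on a set of measure $O(S^{2-1/8+C\delta})$. ∎

We return to the monomial curve $\gamma=\gamma_0$. Let $\xi(s,r)=(\xi_1,1,r)$ be orthogonal to $\gamma'(s)$. Pairing it with the infinitesimal translations and dilations of the curve gives the functions
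$$
z(s,r)=\xi(s,r)\cdot\bigl(x_1+b_1s^{d_1},\ x_2+b_2s^{d_2},\ x_3+b_3s^{d_3}\bigr),\qquad x,b\in\mathbb R^3 .
$$
They form a five-dimensional space $\mathcal V$ of polynomials, affine in $r$, with basis $1,r,\xi_1,s^{d_2},s^{d_3}r$. Call $(s,r)$ *$\sigma$-regular* if $s$, $|r|$, $|\xi_1|$ and $|\xi\cdot\gamma''|$ all lie in $[\sigma,1/\sigma]$.

**Lemma 5.** *Let $(s_0,r_0)$ be $\sigma$-regular.*

*(a) The values of $z,z_s,z_{ss},z_r,z_{rs}$ at this point determine $z\in\mathcal V$.*

*(b) Suppose that $\ell\in\mathcal V$ vanishes at this point and $\ell_r\ne0$ there. If $z\in\mathcal V$ and $z\ell_r-\ell z_r\equiv0$, then $z$ is a multiple of $\ell$.*

*Proof.* (a) Suppose that all five values vanish. We can write $z=\xi\cdot\pi$, where $\pi_j=x_j+b_j\gamma_j-(c+c's)\gamma_j'$, and choose $c,c'$ so that $\pi(s_0)=\pi'(s_0)=0$. Since
$$
\pi_j'=\gamma_j'\,\bigl(b_j-c'd_j-c(d_j-1)/s\bigr),
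$$
we have $z_{ss}=c\,\xi\cdot\gamma''/s_0$ at the point. Hence $c=0$, so $\pi'\equiv0$ and $z=0$.

(b) Suppose that $z$ and $\ell$ are independent, with coefficients $(x,b)$ and $(x',b')$. Both vanish on the curve $\ell=0$ near the point. So the determinant with rows $(x_j+b_js^{d_j})$, $(x_j'+b_j's^{d_j})$ and $(d_js^{d_j})$ vanishes identically. With $n=x\times x'$, it equals $\sum n_jd_js^{d_j}+O(s^{d_1+d_2})$, whence $n_1=n_2=0$. If $n_3\ne0$, then $x_3=x_3'=0$, and the determinant is asymptotic to $d_3n_3s^{d_3}$ as $s\to0$. Thus $n=0$.

Some nontrivial combination of $z$ and $\ell$ therefore has coefficients $(0,b'')$, with $b''$ not parallel to $d=(d_1,d_2,d_3)$. Along the curve, $(s^{d_j}\xi_j)$ is orthogonal to $b''$ and $d$. It thus has a fixed direction $\eta$, and no $\eta_j$ is zero. Any element of $\mathcal V$ vanishing on the curve satisfies $\sum\eta_j(x_js^{-d_j}+b_j)=0$, so that $x=0$ and $b\in\operatorname{span}(b'',d)$. These elements form a line in $\mathcal V$, a contradiction. ∎

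Let $\mu$ be a finite positive measure on the $\sigma$-regular points $\tau=(s,r)$. Let $g_\tau$ be functions on $\mathbb R$, bounded by $1$, with spectra in $\sigma\le|\cdot|\le1/\sigma$. For $z\in\mathcal V$ and an interval $\theta$, define
$$
G(z)=\int g_\tau(z(\tau))\,d\mu(\tau),\qquad G_\theta(z)=\frac1{|\theta|}\int_{s\in\theta}g_\tau(z(\tau))\,d\mu(\tau).
$$
In the next lemma, norms are taken with the weight $W(z)=(1+|z|/R)^{-20}$. The point is that the exponent of $\rho$ exceeds the exponent $3$ in Lemma 1. The proof is a broad–narrow induction of the kind introduced in [BG].

**Lemma 6.** *There are constants $p>p_0\ge6$, $c_0>0$, $C_0$ and an integer $S$ such that the following holds. If $\sigma$ is small, $\rho$ is a negative power of $S$, and $R\ge(\sigma\rho)^{-C_0}$, then*
$$
\|G\|_p^p\lesssim\sigma^{-C_0}\rho^{3+c_0}\|\mu\|^{p-p_0}\sum_{|\vartheta|=\rho}\rho\,\|G_\vartheta\|_{p_0}^{p_0},
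$$
*where $\vartheta$ runs over the $S$-adic intervals of length $\rho$.*

*Proof.* Put $c=\epsilon_1/4$ and $\epsilon_2=c/(2C_1)$, where $C_1$ is the constant in (14) below; it depends only on the $d_j$. Choose in turn $\epsilon_3\ll\epsilon_2$, $p_0\gg1/\epsilon_3$, $p\gg p_0/\epsilon_3$, and $S$ large. Set $A=S^{\epsilon_3}$. In the induction, implicit constants do not depend on $S$, and the exponents in $A^C$ do not depend on these choices.

Let $w_0$ be a power of $1/S$ of size about $(\sigma/S)^C$, with $C$ large. At a cost $w_0^{-O(1)}$ we may assume that the $g_\tau$ have spectra in $[1,1+w_0]$, after dilating $z$. We may also assume that $\mu$ lives in $\theta_0\times[r_0-w_0,r_0+w_0]$, where $|\theta_0|=w_0\ge\rho$.

Here and below we multiply $\mu$ by bump functions $\psi(e(\tau))$, with $e\in\mathcal V$ and $|e|\le R$. This changes each $G_\vartheta$ into $\iint G_\vartheta(z+ae+b)k(a,b)\,da\,db$, where $k$ is a Schwartz function whose transform is $\psi(\zeta_1/\zeta_2)$ for $1\le\zeta_2\le2$. The weighted norms therefore grow by at most a constant factor.

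For an $S$-adic $\theta\subset\theta_0$ with $|\theta|\ge\rho$, put
$$
\|z\|_\theta=|\theta|^2|z|+\sup_{s\in\theta}\bigl(|z(s,r_0)|+|z_r(s)|\bigr),\qquad w_*=S^{-1}(\sigma\rho)^{C_1}.
$$
A *strip* is a set $\{s\in\theta,\ |\ell(s,r)|\le w\}$, where $w_*\le w\le w_0$, $\ell\in\mathcal V$, and
$$
\|\ell-(r-r_0)\|_\theta\le\sqrt{w_0}-\sqrt w .
$$
Shrinking $\theta$ gives another strip. Let $\mathbf C$ be the least constant such that, for all strips and all data with $\mu$ supported in the strip,
$$
\|G_\theta\|_p^p\le\mathbf C\,\Xi,\qquad\Xi=\Bigl(\frac\rho{|\theta|}\Bigr)^{3+c}\Bigl(\frac w{w_*}\Bigr)^{\epsilon_2}\Bigl(\frac{\|\mu\|}{|\theta|}\Bigr)^{p-p_0}\operatorname{avg}_{\vartheta\subset\theta}\|G_\vartheta\|_{p_0}^{p_0}.\tag{12}
$$
The bound $|G_\theta|\le\|\mu\|/|\theta|$ shows that $\mathbf C$ is finite, and that the constant $S^{40}$ suffices when $|\theta|<S^{10}\rho$. We will show that $\mathbf C/2$ suffices otherwise. Then $\mathbf C\le S^{40}$, and the lemma follows with $c_0=c/2$.

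Fix a strip, and normalize $\|\mu\|=|\theta|$. We first identify the strip with the model surface. Let $s_0$ be the left endpoint of $\theta$, and let $t=(s-s_0)/|\theta|$. By Lemma 5(a), there are $Z_1,Z_2,Z_3\in\mathcal V$ having the same five values at $(s_0,r_0)$ as
$$
s-s_0,\qquad(s-s_0)^2,\qquad(s-s_0)(r-r_0).
$$
By the Łojasiewicz inequality their norms are at most $\sigma^{-C}$. So they differ from these functions by $O(\sigma^{-C})(|s-s_0|^3+|r-r_0||s-s_0|^2)$.

Put $X_1=Z_1/|\theta|$ and $X_2=Z_2/|\theta|^2$, and note that $\|X_i\|_\theta\le\sigma^{-C}$. Subtract from $Z_3/|\theta|$ its best uniform approximation by $\operatorname{span}(1,X_1,X_2)$ on the central curve $\{s\in\theta,\ \ell=0\}$, and call the result $Y$. The subtracted coefficients are $O(\sigma^{-C}\sqrt{w_0})$. Hence $\ell_r=1+O(S^{-20})$ and $Y_r=t+O(S^{-20})$.

Let $w'$ be the larger of $w$ and the supremum of $|Y|$ on the central curve, and put
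$$
X_3=\ell/w',\qquad X_4=Y/w',\qquad D=(Y\ell_r-\ell Y_r)/w' .
$$
Then $1,X_1,\dots,X_4$ is a basis of $\mathcal V$. The function $D$ is a polynomial in $t$ alone, with $|D|\le2$ on $[0,1]$. On the strip,
$$
(X_1,X_2,X_3,X_4)=X(t,X_3)+O(S^{-20}),\qquad|X_3|\le w/w'.\tag{13}
$$

We also have $|\ell|,|Y|,|\ell\wedge Y|^{-1}\le(\sigma\rho)^{-C}$, and $\ell$ vanishes at a $\sigma/2$-regular point where $\ell_r\ge\frac12$. These conditions describe a semialgebraic family of compact sets, on which $Y\ell_r-\ell Y_r\not\equiv0$ by Lemma 5(b). The Łojasiewicz inequality bounds the norm of this polynomial below by a power of $\sigma\rho$. The same then holds for its supremum on $\theta$, so
$$
w'\ge(\sigma\rho)^{C_1}.\tag{14}
$$

We now estimate four contributions to $\|G_\theta\|_p^p$.

*Concentrated intervals.* Divide $\theta$ into $S^{10}$ equal intervals $\omega$, and let $\mu_\omega=\mu\{s\in\omega\}/|\omega|$. By Hölder's inequality and (12), those with $\mu_\omega>A^{1/2}$ contribute at most
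$$
\operatorname{avg}_\omega\,1_{\{\mu_\omega>A^{1/2}\}}\,\mu_\omega^{1-p}\|G_\omega\|_p^p\le A^{(1-p_0)/2}S^{40}\mathbf C\,\Xi\le S^{-1}\mathbf C\,\Xi .
$$
Delete these intervals from $\mu$. This increases none of the $\|G_\vartheta\|_{p_0}$.

*Points of cancellation.* A partition of unity in $X_3$ at scale $S^{-10}$, with centers $r_I\in[-1,1]$, gives $G_\omega=\sum_IG_{\omega,I}$. Use the coordinates
$$
z=P_0+P_1X_1+P_2X_2+Q_0X_3+Q_1X_4 .
$$
By (13), the spectrum of $G_{\omega,I}$ lies within $O(S^{-10})$ of $(1,X(t,r_I))$, for each $t$ corresponding to a point of $\omega$. Set
$$
m=\max_\omega\sum_I\Theta*|G_{\omega,I}|,\qquad\Theta=S^{-50}\bigl(1+S^{-10}|(P_0,P,Q)|\bigr)^{-30}.
$$
Apply (12) to each $G_{\omega,I}$. Their normalized masses sum over $I$ to at most $A^{1/2}$, so Hölder's inequality gives $\|m\|_p^p\lesssim S^{10p_0+50}A^{p/2}\mathbf C\,\Xi$. The points where $m>A|G_\theta|$ thus contribute at most $S^{-1}\mathbf C\,\Xi$.

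*Narrower strips.* This contribution is present only if $w'\le S^{1/16}w$. For $b\in\frac1{10}S^{-1/8}\mathbb Z^3$ with $|b|\le S^{1/50}$, put
$$
\ell^b=\ell-w'(b_0+b_1X_1+b_2X_2).
$$
Define $G_\theta^b$ by multiplying $\mu$ by $\phi(S^{1/8}\ell^b/w')$. The new measure lives in a strip of width $2S^{-1/8}w'\le2S^{-1/16}w$. Indeed, this width is at least $w_*$ by (14), and $\|\ell^b-\ell\|_\theta\le S\sigma^{-C}w\le\frac12\sqrt w$.

There are at most $S$ values of $b$. At most $(A/\beta)^C$ of these strips have mass at least $\beta|\theta|$, where $\beta\ge1/S$. To see this, note that such a strip contains triples of points with $t$-separation $\gtrsim\beta/A$ and total $\mu^3$-mass $\gtrsim(\beta|\theta|)^3$. By quadratic interpolation, each such triple lies in at most $(A/\beta)^C$ strips. Therefore (12) gives
$$
\sum_b\|G_\theta^b\|_p^p\lesssim A^CS^{-\epsilon_2/16}\mathbf C\,\Xi .
$$
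This accounts for the points where $\max_b|G^b_\theta|\ge|G_\theta|/10$.

*The remaining points.* Tile $\mathcal V$ by translates of $[-1,1]\times\mathcal B$. Both $m$ and $W$ are comparable to constants on the double of each box. Fix a box with center $z_0$ and a dyadic number $\alpha$. Let $\Omega$ be the set of remaining points in the box with $2\alpha\le|G_\theta|<4\alpha$. If $\Omega$ is nonempty, then $m(z_0)\lesssim A\alpha$, and
$$
\nu=\alpha^{-1}\sum_{\omega,I}G_{\omega,I}(z_0)\ dt|_\omega\otimes\delta_{r_I}
$$
has projected density $O(A)$. The location of the spectra shows that, on the doubled box,
$$
G_\theta(z_0+z)=\alpha e^{iP_0}\widehat\nu(P,Q)+O(\alpha AS^{-8}).
$$
The analogous formulas hold for each $G_\theta^b$, and for the functions $G_{\theta_j}$ belonging to the $S$ children $\theta_j$ of $\theta$.

If $w'\le S^{1/16}w$, then rounding the coefficients of a flat $q$ gives some $b$, and $G_\theta^b$ corresponds to an admissible $\nu_q$. If $w'>S^{1/16}w$, there is no flat $q$. For such a $q$ would be $O(S^{-1/20})$, so $D$ would be within $O(S^{-1/20})$ of a quadratic, whereas $X_4$ has distance $1$ from $\operatorname{span}(1,X_1,X_2)$ on the central curve. In either case Lemma 4 yields
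$$
|\Omega|\lesssim S^{2-\epsilon_1}.\tag{15}
$$

Put $\mu_j=1+\mu\{s\in\theta_j\}/|\theta_j|$, so that $\operatorname{avg}\mu_j\le2$. Since $|G_{\theta_j}|\lesssim A\alpha$, each point of $\Omega$ satisfies $|G_{\theta_j}|\ge\alpha\mu_j/2$ for a fraction $\gtrsim1/A$ of the $j$. With $t_j=j/S$, tile $(P,Q)$-space by translates of the plank
$$
|P_1+2t_jP_2|\le S,\qquad|P_2|\le S^2,\qquad|Q_0+t_jQ_1|\le1,\qquad|Q_1|\le S,
$$
shrunk by a factor $CA$. For $|P_0|\le1$, the function $|G_{\theta_j}|$ varies by at most $\alpha/4$ on each tile meeting the box. Let $n_j$ count the tiles containing a point of the box where $|G_{\theta_j}|\ge\alpha\mu_j/2$.

Two tiles with $|t_j-t_k|\gtrsim1/A$ confine $Q$ to a set of area $A^C$. For each $Q$, (5) confines the corresponding part of $\Omega$ to a set of $P$ of area $A^C$. Hence $|\Omega|\lesssim A^C(\operatorname{avg}n_j)^2$. The geometric mean of this and (15) gives
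$$
|\Omega|\lesssim A^CS^{1-2c}\operatorname{avg}_jn_j\lesssim A^CS^{-3-2c}\operatorname{avg}_j\bigl|\{|G_{\theta_j}|\ge\alpha\mu_j/4\}\cap\text{doubled box}\bigr| .
$$
Multiply by $\alpha^pW(z_0)$, and sum over $\alpha$ and the boxes. By (12), the remaining points contribute at most a constant times
$$
A^CS^{-3-2c}\operatorname{avg}_j\mu_j^{-p}\|G_{\theta_j}\|_p^p\le A^CS^{-c}\mathbf C\,\Xi .
$$

For large $S$ the four contributions give $\|G_\theta\|_p^p\le\frac12\mathbf C\,\Xi$. ∎

We can now prove (4). Fix a center $z^0=(x^0,u^0)$. Let $v=v(s,u_2^0)$ be the multiple of $\gamma'_{u^0/\lambda}(s)$ with $v_1=1$; the map $(s,u_2^0/\lambda)\mapsto v$ is a diffeomorphism onto its image. Let $\mathcal P_v$ have multiplier $\phi(\Lambda\xi\cdot v)$. For $|u-u^0|\le N$, integration by parts in $s$ lets us replace $f$ by $\mathcal P_vf$ in the definition of $F$, with a negligible error. By boundedness and Plancherel's theorem,
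$$
\iint|\mathcal P_vf|^6\,dy\,dv\lesssim(\sigma\Lambda)^{-1}|E| .\tag{16}
$$
Lemma 1, integrated in $u_2$, gives $\|F\|_6^6\lesssim\sigma^{-C}\lambda^{2+C\epsilon}\Lambda^{-4}|E|$. This is the first estimate in (4).

For the second, write $f=\sum f_i$ by a partition of unity in $\xi_3/\xi_2$ at scale $N^{-1/2}$. The $f_i$ are bounded. They have reproducing kernels $k_i$, with slightly larger spectra, which are bounded in $L^1$ and negligible outside $|y|\le N/4$. Apply Lemma 2 to a bounded number of separated subfamilies. We obtain a set $\mathcal E$ of $(y,v)$, of measure $O(\Lambda^{-3/2}|E|)$, outside which $\sum_i\sup_{|y'|\le N}|\mathcal A_vf_i(y+y')|\lesssim1$.

The multiplier of $\mathcal A_v$ does not vanish on the support of that of $\mathcal P_v$. So $\mathcal P_v=\Psi_v*\mathcal A_v$, for a measure $\Psi_v$ of bounded mass with spectrum in the same slab. Define
$$
h_i=\Psi_v*k_i*(1_{\mathcal E^c}\mathcal A_vf_i),\qquad h^{\rm g}=\sum_ih_i,\qquad h^{\rm b}=\mathcal P_vf-h^{\rm g}.
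$$
Then, for every $y$ and $v$,
$$
\sum_i\ \sup_{|y'|\le N/4}|h_i(y+y')|\lesssim1,\qquad\text{and}\qquad\iint|h^{\rm b}|^6\,dy\,dv\lesssim N^6\Lambda^{-3/2}|E| .\tag{17}
$$
For the first bound, observe before convolving with $\Psi_v$ that a ball of radius $N/2$ either contains a point outside $\mathcal E$ or contributes nothing. In particular $h^{\rm g}$ and $h^{\rm b}$ are bounded, and $h^{\rm g}$ satisfies (16). Let $F^{\rm g}$ and $F^{\rm b}$ be the corresponding parts of $F$ near $z^0$. Let $F^{\rm g}_\vartheta$ be the part of $F^{\rm g}$ from $s\in\vartheta$, divided by $|\vartheta|$.

Put $R=N^{1/100}$ and $y_s=x^0+\lambda\gamma_{u^0/\lambda}(s)$. For $|z|\le R^2$, moving from $z^0$ to $z^0+z$ displaces $y_s$ by $\pi_sz+O(R^4/\lambda)$, where $\pi_s$ is linear. Let $\xi^i=(\xi_1,1,iN^{-1/2})$ be orthogonal to $v$. The spectrum of $h_i$ lies within $O(N^{-1/2})$ of the line $\mathbb R\xi^i$.

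Let $m_i(s)$ be $N^{-10}$ plus the $i$-th supremum in (17) at $y=y_s$. Bernstein's inequality in the directions orthogonal to $\xi^i$ gives
$$
h_i(y_s+\pi_sz)=m_i(s)\bigl[g_{s,i}(\xi^i\cdot\pi_sz)+O(R^{-10})\bigr],
$$
where
$$
g_{s,i}(a)=m_i(s)^{-1}\,h_i\bigl(y_s+(0,a,0)\bigr)\,\psi(a/\sqrt N),
$$
and $\psi$ is a Schwartz function with compact spectrum and $\psi(0)=1$. The $g_{s,i}$ are bounded, with spectra in $\sigma\lesssim|\cdot|\lesssim1$.

Under a linear identification of $\mathbb R^5$ with $\mathcal V$, of bounded distortion, we have $\xi^i\cdot\pi_sz=z(s,r_i)$ with $r_i=e^{u_2^0/\lambda}iN^{-1/2}$. By (3), the points $(s,r_i)$ are $\sigma^2$-regular. By (17), the measure $\mu=\sum_i\chi_0(s)m_i(s)\,ds\otimes\delta_{r_i}$ has bounded mass.

We may thus apply Lemma 6, with $\sigma^2$ in place of $\sigma$ and $\rho\sim R^{-1/(2C_0)}$, provided $\kappa$ is small. All the functions involved are bounded, and $\int_{|z|>R^2}W\lesssim R^{-10}$. Consequently
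$$
\begin{aligned}
\int_{|z|\le R}|F(z^0+z)|^p\,dz\ \lesssim\ &\sigma^{-C}\rho^{3+c_0}\sum_\vartheta\rho\int_{|z|\le R^2}|F^{\rm g}_\vartheta(z^0+z)|^6\,W(z)\,dz\\
&+\int_{|z|\le R}|F^{\rm b}(z^0+z)|^6\,dz+R^{-10}.
\end{aligned}
$$

Let $\alpha=\rho^{c_0/(2p)}$, and consider only the centers $z^0$ within $R/2$ of $\{|F|>\alpha\}$. Since $F$ is Lipschitz, the left side is then $\gtrsim\alpha^{p+5}\ge1/R$, and the term $R^{-10}$ can be absorbed.

Integrate over these centers and divide by $R^5$. The functions $h^{\rm g}$ and $h^{\rm b}$ depend on the center only through $u_2^0$, so Lemma 1 applies to the integral in $(x^0,u_1^0)$. Together with (16) and (17), it gives
$$
\alpha^p\,\bigl|\{|F|>\alpha\}\bigr|\lesssim\sigma^{-C}\lambda^{C\epsilon}\bigl(\rho^{c_0}+N^6\Lambda^{-1/2}\bigr)|E| .
$$
Here $\rho$ is comparable to a fixed negative power of $\Lambda$. Taking $\epsilon$ and $\kappa$ small, we obtain the second estimate in (4). This proves (2), and hence the theorem for $p=8$. Larger $p$ follow by interpolation with $L^\infty$.
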